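\documentclass[10pt,journal]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ER}{\mathcal{E}}

\title{Every Backoff Protocol Has Zero Throughput:\\ A Proof by Expanding Truncations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Under a backoff protocol, a message that has collided $j$ times on a shared channel transmits with probability $p_j$ in each slot. For Poisson arrivals, Aldous proved in 1987 that the choice $p_j=2^{-j}$ has zero throughput. For general sequences it is known that the process is not positive recurrent and that the capacity is at most $0.42$. These results leave open whether some sequence delivers messages as fast as they arrive. We show that for every sequence of positive probabilities and every positive arrival rate, the throughput is zero almost surely (a.s.). Hence the capacity of every backoff protocol is zero. The proof compares the channel with noisy auxiliary channels that are periodically reset. Their noise is removed in finitely many stages while the truncation bound expands, so no growth condition on the waiting times is needed. The result also holds for window protocols, for monotone age-based protocols, and under multipacket reception. An example shows that the convergence can be arbitrarily slow.
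\end{abstract}

\section{Introduction}
Backoff is a standard way for uncoordinated users to share a channel, and is the basis of Ethernet \cite{MB}. A user whose transmission collides waits for a random time and tries again. It learns nothing except the outcomes of its own attempts. In Kelly's model \cite{Kelly}, users arrive in a Poisson stream of rate $\lambda$, each with one message. The \emph{throughput} is the long-run number of deliveries per slot. The \emph{capacity} of a protocol is the supremum of the rates $\lambda$ at which the throughput equals $\lambda$.

Zero throughput has been proved under growth conditions on the mean waiting times $1/p_j$. The criterion of Kelly and MacPhee \cite{KM} shows that only finitely many messages are ever delivered when $\ln(1/p_j)=o(j)$. Aldous \cite{Aldous} proved that binary exponential backoff is unstable in the sense that its throughput is zero for every $\lambda>0$. He expected instability to hold for all backoff protocols. For arbitrary sequences, Goldberg, Jerrum, Kannan and Paterson \cite{GJKP} bounded the capacity by $0.42$. To our knowledge this is the best published general bound.

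Goldberg and Lapinskas studied Aldous's conjecture with stability defined as positive recurrence. They proved it for a large class of sequences in \cite{GL1}, and recently for all sequences in \cite{GL2}. However, failure of positive recurrence does not determine the throughput. For example, an infinite-server queue whose service times are finite with infinite mean is not positive recurrent, yet its output rate equals its input rate. For sequences such as $p_j=2^{-2^j}$, the instability proof in \cite{GL1} consists precisely in showing that a mean delay is infinite. Thus it remained possible that a protocol which backs off fast enough has positive capacity.

This paper rules out that possibility. 1) We prove that every backoff protocol has zero throughput at every $\lambda>0$. This lowers the capacity bound of \cite{GJKP} from $0.42$ to $0$, and extends Aldous's zero-throughput theorem to all sequences. It also strengthens \cite{GL2} to the statement that the backlog at time $t$ is $(\lambda+o(1))t$ a.s. 2) We obtain the same conclusion for window protocols with arbitrary window sizes, for monotone age-based protocols, and for receivers that decode any fixed number of simultaneous messages.

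The method resembles the expanding truncations that Lei and Chen \cite{LC}, following \cite{Chen}, use in distributed stochastic approximation. They dispense with growth conditions by resetting a recursion to a fixed state and enlarging its truncation bound. Through auxiliary sequences they then show that finitely many enlargements suffice. Here the resets occur in the analysis: the fixed state is the empty channel, and the bound limits the time between resets. No theorem of \cite{LC} is used.

Table \ref{tab} collects the notation. Section II gives the model and the examples. Section III defines the truncated channels and states the main theorem. Section IV proves it, with the age-based case completed in the Appendices. Section V returns to the examples, and Section VI concludes.

\begin{table}[!t]
\centering\footnotesize
\begin{tabular}{ll}
\hline
Symbol & Meaning\\ \hline\hline
$\lambda$, $\kappa$ & Arrival rate, reception limit of a slot\\
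$a_j$, $w_j$ & Age at, and wait before, the $j$th attempt\\
$m(t)$ & $\sum_j\PP(a_j\le t)$\\
$N(t)$, $B(t)$ & Deliveries and backlog after $t$ slots\\
$\CC(g)$ & Channel with noise level $g$\\
$U_g(t)$ & Number of open slots of $\CC(g)$ in $[0,t)$\\
$h(g,T)$, $\theta(g)$ & $\EE U_g(T)/T$, and its infimum over $T$\\
$D_k$ & The block of slots $[kL,(k+1)L)$\\
$\Po(\mu)$ & Poisson variable with mean $\mu$\\ \hline
\end{tabular}
\caption{Notation}\label{tab}
\end{table}

\section{Problem Formulation and Motivations}
\subsection{Problem Statement}
The slots are numbered $0,1,2,\dots$, and the channel is initially empty. New messages are born at the beginning of each slot. Each message draws an infinite \emph{schedule} of integers $0\le a_1<a_2<\cdots$. Its \emph{waits} are $w_1=a_1+1$ and $w_j=a_j-a_{j-1}$ for $j\ge2$. A \emph{protocol} is a probability law for the schedule.

A message born in slot $s$ is \emph{scheduled} in the slots $s+a_j$, and it transmits in each of them until it is delivered. Fix an integer $\kappa\ge1$. If at most $\kappa$ messages transmit in a slot, then all of them are delivered. Otherwise none is. The classical collision channel has $\kappa=1$.

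Let $N(t)$ be the number of deliveries in $[0,t)$. Let $B(t)$ be the number of messages born in $[0,t)$ and not delivered in $[0,t)$. The problem is to find the limit of $N(t)/t$.

\subsection{Motivation Examples}
\subsubsection{Backoff Protocols}
Given $p_0,p_1,\ldots\in(0,1]$, the waits are independent and
\[
\PP(w_{j+1}=u)=p_j(1-p_j)^{u-1},\qquad u\ge1 .
\]
This is the model of \cite{GL2}. The sequence need not be monotone and may decay at any speed.

\subsubsection{Window Protocols}
The waits are independent, and $w_j$ is uniform on $\{1,\dots,W_j\}$ for given positive integers $W_j$. Implementations usually take this form, and often discard a message after a fixed number of attempts.

\subsubsection{Age-Based Protocols}
Each age $a\ge0$ belongs to the schedule independently with a given probability $\alpha_a$. When $\sum_a\alpha_a$ diverges slowly, as for $\alpha_a\sim1/(a\ln a)$, infinitely many messages are delivered \cite{KM}, and the question is at what rate.

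\section{Expanding Truncations and Vanishing Throughput}
We first describe the auxiliary channels, and then state the assumptions and the theorem.

\subsection{Channels With Expanding Truncations}
Let $\MM$ be a set of messages with finite or infinite schedules, and let $\ER$ be a set of slots, called \emph{erased}. The channel $(\MM,\ER)$ is defined by recursion on $t$:
\begin{itemize}
\item a message is \emph{live} at $t$ if all its scheduled slots before $t$ are closed;
\item slot $t$ is \emph{closed} if $t\in\ER$ or if more than $\kappa$ live messages are scheduled at $t$. Otherwise it is \emph{open}.
\end{itemize}
A message is delivered in its first open scheduled slot. So each open slot has at most $\kappa$ deliveries, and closed slots have none.

For $g\ge0$, let $\CC(g)$ be the channel that contains all arriving messages and in which each slot is erased independently with probability $1-e^{-g}$. Then $\CC(0)$ is the original channel. Let $U_g(t)$ count the open slots of $\CC(g)$ in $[0,t)$, and put
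\begin{equation}
h(g,T)=\frac{\EE U_g(T)}{T},\qquad \theta(g)=\inf_{T\ge1}h(g,T).
\end{equation}
Clearly $N(t)\le\kappa U_0(t)$ and $h(g,T)\le e^{-g}$.

The \emph{truncation of $\CC(g)$ with bound $T$} is reset to the empty state at every multiple of $T$. Its long-run fraction of open slots is $h(g,T)$.

Given $\varepsilon,\delta>0$, choose an integer $r$ with $e^{-r\delta}<\varepsilon$. Define noise levels and expanding bounds by
\begin{align}
g_i&=(r-i)\delta,\quad 0\le i\le r,\qquad T_0=1,\label{sch1}\\
T_{i+1}&=\inf\{T>T_i:\ h(g_{i+1},T)<\varepsilon\}.\label{sch2}
\end{align}
At stage $0$ the noise alone closes nearly all slots. Each later stage lowers the noise and enlarges the bound until the retransmissions make up for the difference. Stage $r$ has no noise. We shall find a $\delta$, independent of the stage, for which all the bounds are finite.

\subsection{Assumptions}
We use A1 together with one of A2 and A3.

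A1 The numbers of births in the slots are independent $\Po(\lambda)$ variables with $\lambda>0$. The schedules are independent and identically distributed (i.i.d.), and are independent of the births.

A2 There are a constant $c\in(0,1]$, numbers $W_j\ge1$, and intervals of integers $I_j\subset[1,W_j]$ such that for every $j$,

a) $\EE w_j\le W_j$ and $|I_j|\ge cW_j$;

b) $\PP(w_j=u\mid w_1,\dots,w_{j-1})\ge c/W_j$ for all $u\in I_j$.

A3 The protocol is age-based, with $\alpha_0\ge\alpha_1\ge\cdots$ and $\sum_a\alpha_a=\infty$.

\begin{rem}
A2 says that each wait is random on its own scale $W_j$. It imposes no relation between different scales. In A3, divergence of the series only says that a message never stops trying.
\end{rem}

\subsection{Main Results}
\begin{thm}\label{main}
Assume A1 and either A2 or A3. Then for every $\kappa\ge1$ the following hold.

i) $\theta(0)=0$. Moreover, for each $\varepsilon>0$ there is $b>0$ such that $\PP(U_0(t)>\varepsilon t)\le e^{-bt}$ for all large $t$.

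ii) As $t\to\infty$,
\begin{equation}
N(t)/t\to0\quad\text{and}\quad B(t)/t\to\lambda\qquad\text{a.s.}
\end{equation}

iii) The probability that slot $t$ is open decreases to $0$. The delay of an additional message inserted in slot $t$ tends to infinity in probability.
\end{thm}

\begin{rem}
The arguments of \cite{KM,Aldous} produce a congestion that lasts forever, and they need the waits to grow slowly enough for this. Theorem \ref{main} allows the congestion to break down infinitely often. It shows that the breakdowns occupy a vanishing fraction of time.
\end{rem}

\section{Proof of Main Results}
In the classical approach, messages that have collided at most $j$ times keep the channel congested until many messages have collided $j+1$ times. This fails when the next wait is far longer than the lifetime of the congestion.

We instead compare two probabilities on a block of $L$ slots. New arrivals congest the block without help with probability $e^{-o(L)}$ (Lemma \ref{start}). Suppose now that $\CC(g+\delta)$ is known to be congested. In $\CC(g)$, the survivors of earlier congested blocks can supply the missing noise $\delta$, and then the block fails to be congested with probability at most $e^{-bL}$ (Lemma \ref{test}). For large $L$, congestion therefore starts much more readily than it stops, and $\CC(g)$ is congested as well (Lemma \ref{step}).

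Comparison with a fully jammed channel appears in \cite{KM,Aldous}. The use of messages with long waits as a reservoir of noise appears in \cite{GL2}. Block arguments are standard for particle systems \cite{Durrett}. The new elements are the induction on the noise level and the comparison of the two probabilities above.

We use three standard tools. Harris's inequality \cite{Harris} states that increasing events of independent real random variables are positively correlated. Hoeffding's inequality \cite{Hoeffding} states that a sum of $n$ independent variables in $[0,T]$ exceeds its mean by $nx$ with probability at most $e^{-2nx^2/T^2}$. The Chernoff bounds give
\begin{equation}\label{cher}
\begin{split}
\PP(\Po(\mu)\le\mu/2)&\le e^{-\mu/8},\\
\PP(\Po(\mu)\ge2\mu)&\le e^{-\mu/3}.
\end{split}
\end{equation}
A1 is assumed throughout.

\subsection{Auxiliary Channels}
\begin{lem}\label{comp}
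Suppose that $\MM'\subset\MM$ and that every slot of $\ER'$ is closed in $(\MM,\ER)$. Then every slot closed in $(\MM',\ER')$ is closed in $(\MM,\ER)$.
\end{lem}
\begin{IEEEproof}
Assume the claim for the slots before $t$. Then a message that is live at $t$ in $(\MM',\ER')$ is also live at $t$ in $(\MM,\ER)$. If $t$ is closed in $(\MM',\ER')$, then either $t\in\ER'$ or more than $\kappa$ such messages are scheduled at $t$. In both cases $t$ is closed in $(\MM,\ER)$.
\end{IEEEproof}

\begin{lem}\label{trunc}
For each $g\ge0$,

i) $h(g,t)\to\theta(g)$ as $t\to\infty$;

ii) if $\theta(g)<\varepsilon$, then there is $b>0$ such that $\PP(U_g(t)>\varepsilon t)\le e^{-bt}$ for all large $t$.
\end{lem}
\begin{IEEEproof}
Fix $T$. Consider the channel formed by the births and erasures in the period $[iT,(i+1)T)$ alone, and let $V_i$ count its open slots in that period. The $V_i$ are i.i.d., lie in $[0,T]$, and have mean $Th(g,T)$. By Lemma \ref{comp},
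\begin{equation}\label{sum}
U_g(t)\le T+\sum_{0\le i<\lfloor t/T\rfloor}V_i .
\end{equation}
Thus $\limsup_t h(g,t)\le h(g,T)$ for every $T$, which gives i). For ii), choose $T$ with $h(g,T)<\varepsilon$ and apply Hoeffding's inequality to \eqref{sum}.
\end{IEEEproof}

\subsection{Local Properties on a Block}
Put $m(t)=\sum_j\PP(a_j\le t)$ and $t_0=\min\{t:m(t)>0\}$. Since schedules are infinite, $m(t)\to\infty$. Among the messages born at or after slot $s$, the number scheduled at $s+t$ is $\Po(\lambda m(t))$.

For $T\le\infty$, let $J(s,T)$ be the event that this number exceeds $\kappa$ for every $t$ with $t_0\le t<T$. This event depends only on the messages born in $[s,s+T)$.

\begin{lem}\label{start}
On $J(s,T)$, all slots in $[s+t_0,s+T)$ are closed in any channel containing the messages born in $[s,s+T)$. Furthermore,
\begin{equation}\label{prod}
\PP(J(s,T))\ge\prod_{t_0\le t<T}\PP\big(\Po(\lambda m(t))>\kappa\big),
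\end{equation}
and the right-hand side is $e^{-o(T)}$ as $T\to\infty$.
\end{lem}
\begin{IEEEproof}
None of these messages is scheduled before $s+t_0$. By induction over the slots of $[s+t_0,s+T)$, all of them remain live and each slot is closed.

For finite $T$, classify these messages by their birth slot and their set of scheduled slots in $[s,s+T)$. The class sizes are independent Poisson variables, and each condition in $J(s,T)$ is increasing in them. Harris's inequality gives \eqref{prod}, and the case $T=\infty$ follows by taking limits. The factors are positive and tend to $1$, so the sum of their logarithms is $o(T)$.
\end{IEEEproof}

The next lemma is essentially due to Kelly and MacPhee \cite{KM}.

\begin{lem}\label{km}
If $m(t)/\ln t\to\infty$, then $\theta(0)=0$.
\end{lem}
\begin{IEEEproof}
By \eqref{cher}, $\sum_t\PP(\Po(\lambda m(t))\le\kappa)<\infty$. Hence $\PP(J(0,\infty))>0$ by \eqref{prod}. The events $J(s,\infty)$ are the shifts of one event of an i.i.d. sequence, so by ergodicity one of them occurs a.s. Then only finitely many slots are open, and $h(0,t)\to0$ by bounded convergence.
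\end{IEEEproof}

For a positive integer $L$, divide time into blocks $D_k=[kL,(k+1)L)$. Given $\rho>0$, the \emph{test channel} on $D_k$ is defined as follows. Its messages are those born in $D_k$. Place $\lceil\rho L\rceil$ points uniformly in $D_k$, independently of each other and of the births and erasures in $D_k$. A slot of $D_k$ is erased in the test channel if it is erased in $\CC(g)$ or receives more than $\kappa$ points.

\begin{lem}\label{test}
Let
\begin{equation}\label{delta}
\delta=-\ln\PP\big(\Po(\rho/2)\le\kappa\big)>0 .
\end{equation}
If $\theta(g+\delta)<\varepsilon$, then there is $b>0$, independent of $L$, such that for all large $L$ the test channel has more than $\varepsilon L$ open slots in $D_k$ with probability at most $e^{-bL}$.
\end{lem}
\begin{IEEEproof}
Extend the points to an infinite i.i.d. sequence. Form a second channel from the first $\nu$ points instead, where $\nu$ is an independent $\Po(\rho L/2)$ variable. The slots now receive independent $\Po(\rho/2)$ numbers of points. So they are erased independently with probability $1-e^{-g-\delta}$, and the number of open slots in $D_k$ has the law of $U_{g+\delta}(L)$.

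If $\nu\le\rho L$, then by Lemma \ref{comp} the test channel has no more open slots than the second channel. The probability in question is therefore at most
\[
e^{-\rho L/6}+\PP\big(U_{g+\delta}(L)>\varepsilon L\big).
\]
Lemma \ref{trunc} ii) completes the proof.
\end{IEEEproof}

\begin{rem}\label{use}
Suppose the points are slots in which distinct older messages actually transmit in $\CC(g)$. Then every slot erased in the test channel is closed in $\CC(g)$. By Lemma \ref{comp}, $\CC(g)$ has no more open slots in $D_k$ than the test channel.
\end{rem}

\subsection{Finiteness of Truncation Bounds}
\begin{lem}\label{step}
Assume A2 or A3, and suppose that $m(t)/\ln t$ does not tend to infinity. Then there are $\delta,\varepsilon_0>0$ such that for all $g\ge0$ and all $\varepsilon\in(0,\varepsilon_0]$,
\begin{equation}\label{imp}
\theta(g+\delta)<\varepsilon\quad\Longrightarrow\quad\theta(g)\le\varepsilon .
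\end{equation}
\end{lem}
\begin{IEEEproof}
We treat A2 here and A3 in Appendix \ref{appB}.

\emph{Step 1: Constants.} Let $S_j=W_1+\cdots+W_j$. Markov's inequality gives $\PP(a_j\le2S_j)\ge1/2$, and hence
\[
m(t)\ge\tfrac12\,|\{j:2S_j\le t\}| .
\]
If $W_j/S_j\to0$, then $\ln S_j=o(j)$ and $m(t)/\ln t\to\infty$, contrary to the hypothesis. So there is $\gamma>0$ such that
\begin{equation}\label{heavy}
W_j\ge\gamma S_j\quad\text{for infinitely many }j .
\end{equation}
Since $S_j\ge j$, we have $W_j\to\infty$ along these indices. Set
\[
R=\Big\lceil\frac{9}{c\gamma}\Big\rceil,\qquad
\rho=\frac{\lambda c^2}{24},\qquad
\varepsilon_0=\frac{\rho}{\kappa R},
\]
and define $\delta$ by \eqref{delta}. These constants do not depend on $g$.

Fix $g$ and $\varepsilon\le\varepsilon_0$ with $\theta(g+\delta)<\varepsilon$, and take $b$ from Lemma \ref{test}. Now let $j\ge2$ be a large index satisfying \eqref{heavy}, and put $L=\lfloor cW_j/2\rfloor\ge cW_j/3$. Call a block \emph{good} if it contains at most $\varepsilon L$ open slots of $\CC(g)$, and \emph{bad} otherwise.

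\emph{Step 2: Relays.} Consider a message born at $s$, and put $u=s+a_{j-1}$. The interval $u+I_j$ has at least $2L$ slots, so it contains a whole block. Let $D$ be the first such block. It lies after slot $u$.

If $u+w_j\in D$, mark the message with probability $c/(W_j\varpi)$, where $\varpi$ is the conditional probability of the realized value of $w_j$ given $w_1,\dots,w_{j-1}$. This is at most $1$ by A2 b). Given $s$ and $w_1,\dots,w_{j-1}$, the message is then marked with probability $cL/W_j\ge c^2/3$. If it is marked, its $j$th scheduled slot is uniform on $D$. Call a marked message a \emph{relay for $D$} if in addition $a_{j-1}\le2S_j$.

A relay for $D_k$ is born before $kL$, and no earlier than
\[
kL-W_j-2S_j\ \ge\ kL-3W_j/\gamma\ \ge\ (k-R)L .
\]
The construction is invariant under shifts by $L$. So for $k\ge R$, the number of relays for $D_k$ is Poisson, and its mean equals the expected number of relays born in one block. This mean is at least
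\[
\lambda L\cdot\tfrac12\cdot\tfrac{c^2}{3}=4\rho L .
\]
By \eqref{cher}, there are at least $2\rho L$ relays for $D_k$, except with probability at most $e^{-\rho L/2}$.

\emph{Step 3: Good blocks persist.} Let $k\ge R$. Condition on the births, erasures and scheduled slots before $kL$, and on the set of relays for $D_k$. This determines which earlier blocks are good and which relays for $D_k$ are undelivered.

For such a relay, the scheduled slots before $kL$ are exactly its first $j-1$. Hence the $j$th scheduled slots of these relays are still i.i.d. and uniform on $D_k$. They are also independent of the births and erasures in $D_k$.

Suppose that $D_{k-R},\dots,D_{k-1}$ are good and that there are at least $2\rho L$ relays for $D_k$. These blocks contain at most $\kappa R\varepsilon L\le\rho L$ deliveries. Thus at least $\lceil\rho L\rceil$ relays are undelivered, and they transmit in $D_k$. Use the slots of the first $\lceil\rho L\rceil$ of them as the points of the test channel. Lemma \ref{test} and Remark \ref{use} give
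\begin{equation}\label{fail}
\PP(D_{k-R},\dots,D_{k-1}\text{ good},\ D_k\text{ bad})\le\eta,
\end{equation}
where $\eta=e^{-\rho L/2}+e^{-bL}$.

\emph{Step 4: Most blocks are good.} Take $L\ge t_0/\varepsilon$ and put $q=\PP(J(0,RL))$. By Lemma \ref{start}, the event $J(iL,RL)$ makes $D_i,\dots,D_{i+R-1}$ good. Since $R$ is fixed, $q=e^{-o(L)}$.

Let $n=\lceil L/q\rceil$ and $k\ge nR$. Split the $nR$ blocks preceding $D_k$ into $n$ consecutive groups of $R$ blocks. The events $J$ for these groups are independent, so none of them occurs with probability $(1-q)^n\le e^{-L}$.

If one of them occurs and $D_k$ is bad, then the first bad block after that group is preceded by $R$ good blocks. There are at most $nR$ possible positions for this block. By \eqref{fail},
\[
\PP(D_k\text{ bad})\le e^{-L}+nR\eta\qquad\text{for all }k\ge nR .
\]
Averaging over $k$ and using Lemma \ref{trunc} i), we obtain
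\[
\theta(g)\le\varepsilon+e^{-L}+nR\eta .
\]
Here $n=e^{o(L)}$, while $\eta$ decays exponentially in $L$ at a rate independent of $j$. Letting $j\to\infty$ along \eqref{heavy} proves \eqref{imp}.
\end{IEEEproof}

\subsection{Proof of Theorem \ref{main}}
i) If $m(t)/\ln t\to\infty$, then $\theta(0)=0$ by Lemma \ref{km}. Otherwise take $\delta,\varepsilon_0$ from Lemma \ref{step}, and run \eqref{sch1}--\eqref{sch2} with any $\varepsilon\in(0,\varepsilon_0]$. Initially $h(g_0,T_0)\le e^{-r\delta}<\varepsilon$.

Suppose that $i<r$, that $T_i$ is finite, and that $h(g_i,T_i)<\varepsilon$. Choose $\varepsilon'$ with $\theta(g_i)<\varepsilon'<\varepsilon$. Since $g_i=g_{i+1}+\delta$, Lemma \ref{step} gives $\theta(g_{i+1})\le\varepsilon'$. By Lemma \ref{trunc} i), $T_{i+1}$ is finite and $h(g_{i+1},T_{i+1})<\varepsilon$.

After $r$ enlargements we reach $h(0,T_r)<\varepsilon$. As $\varepsilon$ can be arbitrarily small, $\theta(0)=0$. The exponential bound follows from Lemma \ref{trunc} ii).

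ii) By i) and the Borel--Cantelli lemma, $U_0(t)/t\to0$ a.s., and so $N(t)/t\to0$ a.s. The sum $B(t)+N(t)$ is the number of births in $[0,t)$, which is $(\lambda+o(1))t$ a.s.

iii) Deleting the messages born in slot $0$ gives a copy of $\CC(0)$ shifted by one slot. By Lemma \ref{comp}, the probability that slot $t$ is open is therefore nonincreasing in $t$. Its Ces\`aro means are $h(0,t)$, which tend to $0$. Hence it tends to $0$.

Again by Lemma \ref{comp}, a message inserted at $t$ can be delivered by slot $t+w$ only if one of the slots $t,\dots,t+w$ is open without it. For fixed $w$, this has vanishing probability. \hfill$\blacksquare$

\section{Throughput for Application Problems}
We now apply Theorem \ref{main} to the protocols of Section II. A1 remains in force.

\subsection{Backoff Protocols}
\begin{cor}\label{back}
For every sequence $p_0,p_1,\ldots\in(0,1]$, every $\lambda>0$ and every $\kappa\ge1$, the backoff protocol satisfies $N(t)/t\to0$ a.s. In particular, its capacity is zero.
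\end{cor}
\begin{IEEEproof}
Take $W_j=1/p_{j-1}$, $I_j=\{1,\dots,\lfloor W_j\rfloor\}$ and $c=1/e$. Then $\EE w_j=W_j$ and $|I_j|\ge W_j/2$. For $0<p<1$ and $1\le u\le1/p$,
\[
p(1-p)^{u-1}\ge p(1-p)^{1/p-1}\ge p/e .
\]
The case $p=1$ is immediate. So A2 holds.
\end{IEEEproof}

The conclusion $N(t)=o(t)$ cannot be supplemented by a rate valid for all sequences.

\begin{exa}
Let $\phi(t)>0$ tend to $0$. We construct a backoff protocol with $\EE N(t)\ge t\phi(t)$ for all large $t$.

Take $p_0=1$. With probability $\lambda e^{-\lambda m(s)}$, exactly one message is born in slot $s$ and no older message is scheduled there. A delivery then occurs. Therefore
\[
\EE N(t)\ge\lambda t\,e^{-\lambda m(t)} .
\]
Choose integers $1\le\tau_1<\tau_2<\cdots$ such that $\phi(t)\le\lambda e^{-\lambda(j+2)}$ for all $t\ge\tau_j$. Put $p_j=2^{-j}/\tau_j$ for $j\ge1$. For $i\ge1$ we have $\PP(a_{i+1}\le t)\le tp_i$. So for $\tau_j\le t<\tau_{j+1}$,
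\[
m(t)\le j+1+\sum_{i>j}tp_i\le j+2 ,
\]
which gives the claim.
\end{exa}

\subsection{Window and Age-Based Protocols}
\begin{cor}
The throughput is zero a.s. for every window protocol, and for every age-based protocol with nonincreasing, nonsummable probabilities.
\end{cor}
\begin{IEEEproof}
A window protocol satisfies A2 with $I_j=\{1,\dots,W_j\}$ and $c=1$. The second class is A3.
\end{IEEEproof}

The same verification applies when the waits are independent and $w_j$ is uniform on a subinterval of $[1,W_j]$ containing at least $cW_j$ integers. This covers any fixed sequence of timeouts with a fixed positive relative jitter.

\subsection{Retry Limits and Mixed Traffic}
\begin{cor}
Fix a protocol satisfying A2 or A3.

i) Suppose that messages are discarded after $K$ attempts. Then
\[
\limsup_{t\to\infty}N(t)/t\le\kappa h(0,K)\quad\text{a.s.},
\]
and this bound tends to $0$ as $K\to\infty$.

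ii) Suppose there is no retry limit, but the channel also carries an arbitrary initial backlog and other users who follow arbitrary rules. Then the total throughput of all users is zero a.s.
\end{cor}
\begin{IEEEproof}
i) A message has at most $K$ scheduled slots in a period of length $K$. So the retry limit does not affect the variables $V_i$ in \eqref{sum} when $T=K$, and that bound remains valid. Apply the strong law of large numbers, Lemma \ref{trunc} i) and Theorem \ref{main} i).

ii) On each sample path, regard every additional transmission as a message with a single scheduled slot. By Lemma \ref{comp}, every open slot is also open in $\CC(0)$.
\end{IEEEproof}

\section{Concluding Remarks}
Every backoff protocol has zero throughput under Poisson arrivals, however its waiting times grow. The same holds for window protocols and monotone age-based protocols.

We have not determined the throughput for an arbitrary law of the schedule. The proof needs some long waits to be spread over whole blocks, and a general schedule need not have this property. The model also has no common clock, which is essential: with one, stable protocols exist at positive arrival rates \cite{GMPS}.

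\appendices
\numberwithin{equation}{section}
\section{A Lemma on Weighted Majorities}
Under A3, the survivors of one block may return over so many time scales that the number $R$ of relevant blocks is unbounded. The following lemma replaces Step 4 above, with a bound that does not depend on $R$. Its labelling argument is a standard proof of the biased Erd\H{o}s--Ko--Rado inequality for bias $1/\ell$.

\begin{lem}\label{maj}
Let $\pi_1,\dots,\pi_R\ge0$, and let $X_0,X_1,\dots$ take values in $\{0,1\}$. Suppose that for $k\ge R$, the probability $\PP(X_k=1\mid X_0,\dots,X_{k-1})$ is always at least $q>0$, and is at least $1-\eta$ whenever
\begin{equation}\label{half}
\sum_{d=1}^R\pi_dX_{k-d}\ge\frac12\sum_{d=1}^R\pi_d .
\end{equation}
If $\ell$ is a positive integer with $\ell\eta\le q$, then
\[
\limsup_{k\to\infty}\PP(X_k=0)\le1/\ell .
\]
\end{lem}
\begin{IEEEproof}
Independently for each $k\ge R$, declare $k$ a \emph{source} with probability $q$, and give it a uniform label in $\{1,\dots,\ell\}$. For each label $i$, define a sequence $Y^i$ as follows. Put $Y^i_k=0$ for $k<R$. At a source, $Y^i_k=0$ if and only if the label is $i$. At any other $k\ge R$, $Y^i_k=1$ if and only if \eqref{half} holds for $Y^i$.

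Given its past, $Y^1_k$ equals $1$ with probability $1-q/\ell\le1-\eta$ when \eqref{half} holds for $Y^1$, and with probability at most $q$ otherwise. Condition \eqref{half} is increasing in the sequence. So generating $X_k$ and $Y^1_k$ from a common uniform variable at each step gives a coupling with $X_k\ge Y_k^1$ for all $k$.

Almost surely there is a run of $R$ consecutive sources. From the first such run onward, at most one of $Y^1_k,\dots,Y^\ell_k$ is zero for each $k$. This is clear at sources. At other indices it follows by induction, because two subsets of $\{1,\dots,R\}$ that each carry more than half of the weight must intersect. The $\ell$ sequences have the same law, so $\PP(Y^1_k=0)\le1/\ell+o(1)$.
\end{IEEEproof}

\section{Proof of Lemma \ref{step} Under A3}\label{appB}
\emph{Step 1: Constants.} Here $m(t)=\sum_{a\le t}\alpha_a$, so the hypothesis excludes $a\alpha_a\to\infty$. Hence there is $C>0$ such that $\alpha_{L/2}\le C/L$ for infinitely many even $L$. Set
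\[
\rho=\frac{\lambda e^{-3C}}{32},\qquad\varepsilon_0=\frac{\lambda}{8\kappa},
\]
and define $\delta$ by \eqref{delta}. Fix $g$ and $\varepsilon\le\varepsilon_0$ with $\theta(g+\delta)<\varepsilon$, and take $b$ from Lemma \ref{test}. Let $L\ge\max\{2C,t_0/\varepsilon\}$ be a large one of these even integers. Then $1-\alpha_i\ge e^{-2C/L}$ for all $i\ge L/2$.

\emph{Step 2: The next attempt.} Define
\[
f(u)=\alpha_{L+u}\prod_{i=L}^{L+u-1}(1-\alpha_i),\qquad u\ge0 .
\]
By A3, $f$ is nonincreasing and sums to $1$. Also
\[
\sum_{u\ge L}f(u)=\prod_{i=L}^{2L-1}(1-\alpha_i)\ge e^{-2C}.
\]
A message born in the first half of $D_k$ has some age $a\in(L/2,L]$ in slot $(k+1)L$. Independently of its past, its first scheduled slot after $D_k$ is $(k+1)L+u$ with probability
\[
\alpha_{a+u}\prod_{i=a}^{a+u-1}(1-\alpha_i)\ge e^{-C}f(u).
\]
Put $\pi_d=e^{-C}Lf(dL)$ for $d\ge1$. Each slot of $D_{k+d}$ then has probability at least $\pi_d/L$. Since $f$ is nonincreasing,
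\[
\sum_{d\ge1}\pi_d\ge e^{-C}\sum_{u\ge L}f(u)\ge e^{-3C}.
\]
Choose $R$, which may depend on $L$, with $\sum_{d\le R}\pi_d\ge e^{-3C}/2$.

The next attempt of such a message can thus be generated as follows. With probability $\pi_d$, for $1\le d\le R$, it becomes a \emph{relay for $D_{k+d}$}, and its next scheduled slot is uniform on that block. Otherwise the slot is drawn from the residual law.

\emph{Step 3: Block variables.} Toss a fair coin for each message born in the first half of $D_k$. Let $Y_k$ and $Z_k$ be the numbers of heads and tails. They are independent $\Po(\lambda L/4)$ variables.

Let $H_k$ be the event that $Y_k\ge\lambda L/8$ and that the test channel has at most $\varepsilon L$ open slots in $D_k$. Define $G_k$ in the same way, but with no points added. Then $G_k\subset H_k$. By \eqref{cher} and Lemmas \ref{start} and \ref{test},
\begin{align*}
\PP(G_k)&\ge q:=\PP(J(0,L))-e^{-\lambda L/32}=e^{-o(L)},\\
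\PP(H_k)&\ge1-e^{-bL}-e^{-\lambda L/32}.
\end{align*}

Reveal the channel one block at a time. The history before $D_k$ includes which messages are relays for $D_k$, but not their slots in $D_k$. If there are at least $\rho L$ such relays, use the slots of the first $\lceil\rho L\rceil$ as the test points, and let $X_k$ be the indicator of $H_k$. Otherwise let $X_k$ be the indicator of $G_k$.

If $X_k=0$, no relays are created from $D_k$. If $X_k=1$, then $\CC(g)$ has at most $\varepsilon L$ open slots in $D_k$, by Lemma \ref{comp} and Remark \ref{use}. There are then at most $\kappa\varepsilon L\le Y_k$ deliveries in $D_k$. So at least $Z_k$ messages born in its first half remain undelivered.

Classify the births in $D_k$ by birth slot, coin, and scheduled slots within $D_k$. Given the history, the erasures and the test points, the class sizes are independent Poisson variables. Both $\{X_k=1\}$ and $\{Z_k\ge z\}$ are increasing in them, the former by Lemma \ref{comp}. Apply Harris's inequality and average over the erasures and the points. It follows that, given the history and $X_k=1$, the variable $Z_k$ stochastically dominates $\Po(\lambda L/4)$.

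Using extra randomness, we can therefore choose $Z_k'\le Z_k$ whose conditional law is exactly $\Po(\lambda L/4)$. Apply the procedure of Step 2 to the first $Z_k'$ undelivered messages born in the first half of $D_k$. Given the history and $X_k=1$, the numbers of relays created for $D_{k+1},\dots,D_{k+R}$ are then independent, with laws $\Po(\lambda L\pi_d/4)$. Each relay does transmit in its block, since it makes no attempt in between.

\emph{Step 4: Most blocks have $X_k=1$.} The conditional law of $X_k$ given the history depends only on the number of relays for $D_k$. Hence $(X_k)$ has the same law as in the following construction. Draw independent variables $Z_{k,d}\sim\Po(\lambda L\pi_d/4)$ in advance, and let $D_k$ receive
\[
\sum_{d=1}^{R\wedge k}X_{k-d}\,Z_{k-d,d}
\]
relays. The variables $Z_{k-d,d}$ are not used in generating $X_0,\dots,X_{k-1}$. Given the latter, the number of relays for $D_k$ is thus Poisson with mean $(\lambda L/4)\sum_d\pi_dX_{k-d}$.

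If \eqref{half} holds, this mean is at least $\lambda e^{-3C}L/16=2\rho L$. By \eqref{cher}, the hypotheses of Lemma \ref{maj} are satisfied with the above $q$ and with
\[
\eta=e^{-\rho L/4}+e^{-bL}+e^{-\lambda L/32}.
\]
Take $\ell=\lfloor q/\eta\rfloor$. Lemmas \ref{maj} and \ref{trunc} i) give $\theta(g)\le\varepsilon+1/\ell$. Since $q=e^{-o(L)}$ and $\eta$ is exponentially small, $\ell\to\infty$ as $L\to\infty$ through the chosen integers. This proves \eqref{imp}. \hfill$\blacksquare$

\end{document}
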